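\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand\F{\mathbb F_2}
\newcommand\E{\operatorname{\mathbb E}}
\renewcommand\P{\operatorname{\mathbb P}}
\newcommand\Var{\operatorname{Var}}
\newcommand\rk{\operatorname{rk}}
\newcommand\codim{\operatorname{codim}}
\newcommand\tr{\operatorname{tr}}
\newcommand\RM{\operatorname{RM}}
\newcommand\whp{\textbf{whp}}
\newcommand\eps{\varepsilon}
\newcommand\cC{\mathcal C}
\newcommand\cL{\mathcal L}

\begin{document}
\title[Random errors in Reed--Muller codes of growing codegree]
{Reed--Muller codes of growing codegree achieve capacity for random errors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Reed--Muller code of length $2^m$ and degree $m-r-1$ has
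$N=\sum_{i\le r}\binom mi$ parity checks. It corrects $(1-o(1))N/m$ random
errors with probability tending to 1, provided $r\to\infty$ and
$r=o(\sqrt{m/\log m})$. This is best possible, and shows that these
high-rate codes achieve capacity on the binary symmetric channel.
\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

The \emph{Reed--Muller code} $\RM(m,d)$ consists of the functions
$\F^m\to\F$ given by polynomials of degree at most $d$. Its dimension is
$N_d(m):=\sum_{i\le d}\binom mi$. We study the code $\RM(m,m-r-1)$, which
is dual to $\RM(m,r)$, and call $r$ its \emph{codegree}. It has
$N:=N_r(m)$ parity checks and minimum distance $2^{r+1}$.

A set $E\subseteq\F^m$ is \emph{correctable} if a codeword that is altered
in the positions $E$ remains the unique codeword nearest to the result.
At most $2^N$ sets are correctable. When $r$ is small, each error position
takes about $m$ bits to describe, so no code with these parameters can
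correct many more than $N/m$ random errors.

We show that Reed--Muller codes reach this bound when $r=r(m)$ satisfies
\begin{equation}\label{range}
 r\to\infty,\qquad r=o\bigl(\sqrt{m/\log m}\bigr).
\end{equation}
Limits are taken as $m\to\infty$, and \whp{} (\emph{with high probability})
means with probability $1-o(1)$. Logarithms and entropies are to base 2.

\begin{theorem}\label{T1}
Suppose that \eqref{range} holds, and fix $\eps\in(0,1)$. Then, \whp, a
uniformly random set of $t$ positions is correctable for $\RM(m,m-r-1)$ if
$t\le(1-\eps)N/m$, and is not correctable if $t\ge(1+\eps)N/m$.
In the first case the failure probability is $2^{-\Omega(m/r)}$.
\end{theorem}

The problem comes from Abbe, Shpilka and Wigderson \cite{ASW}, who
considered random erasures and random errors at rates tending to 0 and
to 1. They proved that Reed--Muller codes achieve capacity in three of
these four cases. In the fourth, errors at high rate, they worked in the
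range $r=o(\sqrt{m/\log m})$ and showed that
$(1-o(1))N_{\lfloor(r-1)/2\rfloor}(m)$ errors can be corrected, roughly the
square root of the number in Theorem~\ref{T1}. Our theorem settles this
fourth case throughout their range whenever $r\to\infty$; see
Section~\ref{S:bsc} for the statement in terms of capacity.

Efficient decoders for the square root bound were given by Saptharishi,
Shpilka and Volk \cite{SSV} and by Kopparty and Potukuchi \cite{KP}, and
Sberlo and Shpilka \cite{SS} enlarged the range of degrees in the other
three cases. At rates bounded away from 0 and 1, capacity was established
for erasures by Kudekar et al.\ \cite{KKM}, and for errors by Reeves and
Pfister \cite{RP} (bit error) and Abbe and Sandon \cite{AS} (block error).
Those theorems do not cover \eqref{range}, where the rate is
$1-2^{-m+o(m)}$. (For a survey, see \cite{ASY}.)

\begin{remark}
Some lower bound on $r$ is needed. If $r=2$, then any four positions lie
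in the support of a codeword of weight 8, so they are not correctable,
although $N/m\sim m/2$. We do not treat bounded $r\ge3$, or $r$ of order
$\sqrt{m/\log m}$ and above. Nor does our proof give an efficient decoder.
\end{remark}

The proof uses entropy sumset inequalities to extract from the syndrome a
large space of polynomials vanishing at the errors. Such inequalities were
applied to Reed--Muller codes of constant rate by Abbe, Sandon, Shashkov
and Viazovska \cite{ASSV}. Linear algebra then confines the errors to a
short list, and a second moment calculation removes the false entries. The
idea of combining nested codes with their symmetries in order to reduce a
variance is taken from \cite{RP,AS}.

\section{Syndromes, ranks and projections}\label{S:prel}

Assume \eqref{range} from now on, and put
\[
 s:=r-1,\qquad D:=N_s(m),\qquad L:=m/r.
\]
Then
\begin{equation}\label{scales}
 r=o(\sqrt m),\qquad \sqrt m=o(L),\qquad \log N=o(L),\qquad L=o(m).
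\end{equation}
In particular, a bound $2^{-\Omega(L)}$ absorbs any fixed power of $N$.
If $d\in\{s,r\}$, $k=m-O(L)$ and $0\le j=O(L)$, then
$N_d(k)\sim\binom kd$, and
\begin{equation}\label{ratios}
 \frac{N_d(k)}{N_{d-1}(k)}\sim L,\qquad
 \frac{N_d(k-j)}{N_d(k)}=e^{-j/L}+o(1).
\end{equation}

For $z\in\F^k$, let $\phi_d(z)\in\F^{N_d(k)}$ list the values at $z$ of the
multilinear monomials of degree at most $d$. The linear functionals on
$\F^{N_d(k)}$ are thus the polynomials of degree at most $d$. The
\emph{syndrome} of a set of points, or of a matrix having these points as
its columns, is the sum of their images under $\phi_r$. A set $E$ is
correctable exactly when no other set of size at most $|E|$ has the same
syndrome. It follows that subsets of correctable sets are correctable.

If $A$ is an affine map, then $\phi_d(Az)$ is a linear function of
$\phi_d(z)$. Hence the syndrome of a collection of points determines the
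syndrome of its image under $A$.

Let $u_1,u_2,\dots$ be independent uniform points of $\F^m$, and let $X$ be
the matrix with columns $u_1,\dots,u_t$. A superscript $k$ denotes
restriction to the first $k$ coordinates, and
\[
 S(t,k):=\sum_{i=1}^t\phi_r(u_i^k)
\]
is the syndrome of $X^k$. Given $X$, choose $X'$ uniformly among the
$m\times t$ matrices with the same syndrome. Then $X'$ is also uniformly
distributed. Theorem~\ref{T1} will follow from a statement about a single
column of $X'$.

\begin{theorem}\label{T2}
Let $t$ be odd, with $t\sim(1-\eps)N/m$. With probability
$1-2^{-\Omega(L)}$, the first column of $X'$ is one of the columns of $X$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{T1}]
For the first assertion it suffices, by monotonicity, to consider the least
odd $t\ge(1-\eps)N/m$. The columns of a uniform matrix are distinct except
with probability at most $t^22^{-m}$. So Theorem~\ref{T2} and a union bound
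show that, with probability $1-2^{-\Omega(L)}$, the columns of $X$ form a
set $E$ of size $t$ and $X'$ is one of its $t!$ orderings.

Suppose that $E$ is not correctable. Then some $E'\ne E$ has the same
syndrome and size $t-2a$, with $a\ge0$ an integer, since the syndrome
determines the parity of the size. Adding $a$ further points to $E'$, each
twice, gives at least $\binom{2^m-t}{a}t!/2^a\ge t!$ other matrices with
this syndrome. So $X'$ fails to be an ordering of $E$ with conditional
probability at least $1/2$. The first assertion follows.

For the second, it suffices to take $t=\lceil(1+\eps)N/m\rceil$. The number
of sets of size $t$ is then at least $(2^m/t)^t=2^{(1+\eps-o(1))N}$, and at
most $2^N$ of them are correctable.
\end{proof}

For $Y\subseteq\F^k$, let $\rk_d(Y)$ be the dimension of the span of
$\phi_d(Y)$. Equivalently, it is the dimension of the space of functions on
$Y$ given by polynomials of degree at most $d$. It is unchanged by
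translation of $Y$. The next lemma is known; part (ii) is contained in
results of Wei \cite{Wei} and of Keevash and Sudakov \cite{KS}.

\begin{lemma}\label{Lrank}
Let $Y\subseteq\F^k$, and let $d\ge1$ and $a\ge0$ be integers.
\begin{enumerate}
\item[(i)] $\rk_{d-1}(Y)/N_{d-1}(k)\ge\rk_d(Y)/N_d(k)$.
\item[(ii)] If $|Y|\ge2^a$, then $\rk_d(Y)\ge N_d(a)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Order the multilinear monomials by degree and then lexicographically. Call
one \emph{standard} if, on $Y$, it is not a linear combination of earlier
ones. There are $|Y|$ standard monomials, $\rk_d(Y)$ of them have degree at
most $d$, and every divisor of a standard monomial is standard. By double
counting, the proportion of monomials of degree $i$ that are standard is
non-increasing in $i$. This gives (i).

If $\rk_d(Y)<N_d(a)$, then for some $i\le d$ there are fewer than
$\binom ai$ standard monomials of degree $i$. By the Kruskal--Katona
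theorem there are then at most $\binom a{i'}$ of each degree $i'>d$. Hence
$|Y|<2^a$.
\end{proof}

Fix $\beta<1$ and let $k=m-O(L)$. By (ii) and \eqref{ratios}, a uniform
point $u\in\F^k$ satisfies
\begin{equation}\label{escape}
 \P\bigl(\phi_s(u)\in U\bigr)=2^{-\Omega(L)},
\end{equation}
uniformly over subspaces $U$ with $\dim U\le\beta N_s(k)$.

We also use Fourier analysis on matrices, with characters
$\chi_B(Y):=(-1)^{\tr(B^{\mathsf T}Y)}$. If $\cC$ is a space of row vectors
of dimension $\rho$, then the number of matrices with $k$ rows and row
space $\cC$ is $n_k(\cC)=\prod_{0\le i<\rho}(2^k-2^i)$. Thus
\begin{equation}\label{orbits}
 n_l(\cC)\le2^{-(k-l)\rho}\,n_k(\cC)\qquad(l\le k).
\end{equation}

\begin{lemma}\label{Lproj}
Let $Q:\F^{l\times t}\to[0,1]$, and let $A$ be a uniformly random linear
surjection $\F^k\to\F^l$. Then $\E_AQ(AX^k)$ has mean $\E Q(X^l)$ and
variance at most $2^{-(k-l)}$.
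\end{lemma}

\begin{proof}
For each $A$ the matrix $AX^k$ is uniform, which gives the mean. Write
$Q=\sum_B\widehat Q(B)\chi_B$. We have
$\chi_B(AX^k)=\chi_{A^{\mathsf T}B}(X^k)$, and $A^{\mathsf T}B$ is uniform
among the matrices with $k$ rows and the same row space as $B$. So the
variance equals
\[
 \sum_{\cC\ne0}\frac1{n_k(\cC)}
 \Bigl(\sum_{B\text{ with row space }\cC}\widehat Q(B)\Bigr)^2,
\]
where $\dim\cC\le l$. By the Cauchy--Schwarz inequality and \eqref{orbits},
this is at most $2^{-(k-l)}\sum_B\widehat Q(B)^2\le2^{-(k-l)}$.
\end{proof}

\section{Locators and lists}\label{S:main}

We will repeatedly add some errors or discard some coordinates, so we
consider all parameters below capacity together. Call a pair $(t,k)$ of
integers depending on $m$ \emph{subcritical} if $0\le m-k=O(L)$ and, for
some constant $c>0$ and all large $m$,
\begin{equation}\label{sub}
 c\le \frac{tm}{N_r(k)}\le1-c.
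\end{equation}
Then $t=\Theta(N/m)=\Theta(D/r)$. By \eqref{ratios}, the pair
$(t+\lfloor\eta t\rfloor,k-\lfloor\eta L\rfloor)$ is also subcritical if
the constant $\eta>0$ is small enough. Implicit constants may depend on the
pair and on all other constants chosen, and $m$ is always assumed large.

Consider rules that assign to each syndrome $S$ a set
$V(S)\subseteq\F^k$, in such a way that
\[
 \P\bigl(u_1^k\notin V(S(t,k))\bigr)=2^{-\Omega(L)}.
\]
Such a rule is a \emph{locator of density $\beta$} for $(t,k)$ if
$\rk_s(V(S))\le\beta N_s(k)$ for every $S$. It is a \emph{list of exponent
$\gamma$} if $|V(S)|\le2^{\gamma L}$ for every $S$. Here $\beta$ and
$\gamma$ are positive constants.

A locator may still contain $2^{m-O(L)}$ points, so a list is much more
informative. The first two lemmas below pass back and forth between the two
notions. The other two concern the sums $X\alpha$ of columns of $X$, where
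$\alpha\in\F^t$; we write $|\alpha|$ for the Hamming weight. The proofs
occupy Sections~\ref{S:entropy}--\ref{S:var}.

\begin{lemma}\label{LA}
\textup{(i)} Every subcritical pair has a locator of some density
$\beta<1$.

\textup{(ii)} If $H(u_1^k\mid S(t,k))=o(m)$ for every subcritical pair,
then every subcritical pair has locators of all positive densities.
\end{lemma}

\begin{lemma}\label{LB}
\textup{(i)} Every subcritical pair has a list of some exponent.

\textup{(ii)} If every subcritical pair has locators of all positive
densities, then every subcritical pair has lists of all positive exponents.
\end{lemma}

\begin{lemma}\label{LC}
For every subcritical pair $(t,k)$ there is $\beta>0$ such that each
locator $V$ of density $\beta$ satisfies
\[
 \P\bigl(X^k\alpha\notin V(S(t,k))\bigr)\ge1/N
 \qquad\text{whenever }2\le|\alpha|\le t-2.
\]
\end{lemma}

Call $\alpha\in\F^t$ \emph{simple} if $\binom t{|\alpha|}\le2^{m/4}$. There
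are at most $(t+1)2^{m/4}$ simple vectors.

\begin{lemma}\label{LD}
Let $t\le N$ and $k=m-j$, where $j=\Theta(L)$. Let $z\in\F^m$ be a random
point such that the law of $(z,X)$ is invariant under the action of
$\mathrm{GL}_m(\F)$ and under permutations of the columns of $X$. Put
$p_\alpha:=\P(z=X\alpha)$. If $\cL\subseteq\F^k$ is determined by $X^k$,
and always $|\cL|\le2^{j/2}$, then
\[
 \P(z^k\in\cL)=\sum_{\alpha\text{ simple}}p_\alpha\P(X^k\alpha\in\cL)
 +O(2^{-j/4}).
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{T2}]
By Lemma~\ref{LB}(i), every subcritical pair satisfies
\[
 H(u_1^k\mid S(t,k))\le1+O(L)+2^{-\Omega(L)}m=o(m).
\]
So the second parts of Lemmas~\ref{LA} and~\ref{LB} provide locators of all
positive densities and lists of all positive exponents.

Now let $t$ be as in the theorem. Choose $\eta>0$ such that $(t,k)$ is
subcritical, where $j=\lfloor\eta L\rfloor$ and $k=m-j$. For this pair take
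a locator $V$ as in Lemma~\ref{LC} and a list $Z$ of exponent $\eta/3$. Put
$\cL:=V(S(t,k))\cap Z(S(t,k))$.

Let $z$ be the first column of $X'$. Since $X'$ is uniform and has the same
syndrome as $X$, the pair $(z^k,S(t,k))$ is distributed as
$(u_1^k,S(t,k))$. Therefore
\[
 \P(z^k\in\cL)=1-2^{-\Omega(L)}.
\]
Invertible affine maps preserve equality of syndromes. Hence the law of
$(z,X)$ is invariant under them, as well as under permutations of the
columns of $X$.

If $|\alpha|$ is even, then translating all points by $v$ translates
$z+X\alpha$ by $v$, so $p_\alpha=2^{-m}$. As $t$ is odd, this covers
$|\alpha|=0$ and $|\alpha|=t-1$. If $|\alpha|=t$, then $X\alpha=X'\alpha$
because the sum of the columns is part of the syndrome, and again
$p_\alpha=2^{-m}$.

Let $q_1$ be the sum of $p_\alpha$ over $|\alpha|=1$, and let $q_2$ be the
sum over simple $\alpha$ with $2\le|\alpha|\le t-2$. Lemmas~\ref{LC}
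and~\ref{LD} give
\begin{equation}\label{q1}
 1-2^{-\Omega(L)}\le q_1+(1-1/N)q_2.
\end{equation}
On the other hand, $\P(X\alpha=X\alpha')=2^{-m}$ for $\alpha\ne\alpha'$, so
Bonferroni's inequality gives
\begin{equation}\label{q2}
 q_1+q_2\le1+(t+1)^22^{m/2}2^{-m}.
\end{equation}
Comparing \eqref{q1} and \eqref{q2}, we find
$q_2\le N2^{-\Omega(L)}=2^{-\Omega(L)}$, and then
$q_1\ge1-2^{-\Omega(L)}$. The probability that $z$ is a column of $X$ is at
least $q_1-t^22^{-m}$.
\end{proof}

\section{Entropy}\label{S:entropy}

\begin{proof}[Proof of Lemma~\ref{LA}]
Let $(t,k)$ be subcritical. For a small constant $\eta>0$, put
\[
 n:=\lfloor\eta t\rfloor,\qquad T:=t+n,\qquad
 k_1:=k-\lfloor\eta L\rfloor,\qquad K:=\lceil\sqrt m\rceil,
\]
where $\eta$ is chosen so that $(T,k-2\lfloor\eta L\rfloor)$ is
subcritical. Then so is $(T,k_1)$. Note that $r=o(K)$ and $K=o(L)$. We will
sample $K$ independent explanations of a syndrome. Together they contain
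far more than $D$ points, and yet their span will have large codimension.

\smallskip\noindent
\textbf{Step 1: choosing the number of coordinates.}
Write $S_l:=S(T,l)$. For a given $l$, let $W$ be the span of
$\phi_s(u_1^l),\dots,\phi_s(u_T^l)$, and let
\[
 w:=\sum_{i=1}^T(u_i)_{l+1}\,\phi_s(u_i^l),\qquad
 w':=\sum_{i=1}^T(u_i)_{l+2}\,\phi_s(u_i^l).
\]
Given the points $u_i^l$, the vectors $w$ and $w'$ are independent and
uniform on $W$. Put
\[
 e_l:=H(w\mid S_l),\qquad I_l:=I(w;w'\mid S_l).
\]
Sorting the monomials according to the new variables that they contain, we
see that $S_{l+1}=(S_l,w)$, and that $S_{l+2}$ consists of $S_l,w,w'$ and
$N_{s-1}(l)$ further bits. Hence
\[
 e_l=H(S_{l+1})-H(S_l),\qquad e_l+e_{l+1}\le2e_l-I_l+N_{s-1}(l).
\]
Since $e_l\le D$ and $\sum_{l<m}N_{s-1}(l)\le D$, the second relation
gives $\sum_{k_0\le l<k_1}I_l\le2D$ for any $k_0<k_1$. As $KD=o(N)$, we
obtain
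\begin{equation}\label{tele}
 \sum_{k_0\le l<k_1}(e_l+3KI_l)\le H(S_{k_1})-H(S_{k_0})+o(N).
\end{equation}

For (i), we have $H(S_{k_1})\le Tm\le(1-c)N_r(k_1)$ for some constant
$c>0$. By \eqref{ratios}, we can choose $k_0=k_1-O(L)$ with
$N_r(k_0)\le\frac c2N_r(k_1)$. Then
\[
 \sum_{k_0\le l<k_1}N_s(l)=N_r(k_1)-N_r(k_0)\ge(1-c/2)N_r(k_1).
\]
Since $1-c<(1-c/2)^2$, it follows from \eqref{tele} that some $l$ in this
range has $e_l+3KI_l\le(1-c/2)N_s(l)$.

For (ii), take $k_0=k-2\lfloor\eta L\rfloor$. The hypothesis gives
\[
 H(S_{k_0})\ge Tk_0-T\,H(u_1^{k_0}\mid S_{k_0})=Tk_0-o(N),
\]
while $H(S_{k_1})\le Tk_1=Tk_0+o(N)$. So the sum in \eqref{tele} is $o(N)$,
and some $l$ has $e_l+3KI_l=o(D)$. Moreover,
$N_s(l)\ge(e^{-2\eta}-o(1))N_s(k)$.

In both cases, as $n=o(D)$, we have found $l<k_1$ and a constant $\theta>0$
with
\begin{equation}\label{theta}
 N_s(l)-(e_l+3KI_l)-n\ge\theta N_s(k).
\end{equation}
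In case (ii), $\theta$ can be made arbitrarily close to 1 by reducing
$\eta$. Fix this $l$, and write $e=e_l$ and $I=I_l$.

\smallskip\noindent
\textbf{Step 2: the span of $K$ explanations.}
Given $S_{l+1}$, take $K$ independent copies $(W_a,w'_a)$ of $(W,w')$ from
its conditional law, independently of the actual points. Put
$w''_a:=w+w'_a$ and
\[
 y:=w'_1+w'_2=w''_1+w''_2.
\]
The following calculation is the entropic Balog--Szemer\'edi--Gowers
argument \cite{Tao,GGMT}. Each of $w'_a$ and $w''_a$ has entropy $e$ given
$S_l$. Thus
\[
 H(y,w'_1\mid S_l)\le2e,\qquad H(y,w''_1\mid S_l)\le2e,
\]
whereas
\[
 H(y,w'_1,w''_1\mid S_l)=H(w,w'_1,w'_2\mid S_l)=e+2(e-I).
\]
By submodularity, $H(y\mid S_l)\le e+2I$. Since
$H(w'_1\mid S_{l+1})=e-I$, this shows that
\begin{equation}\label{doubling}
 H(w'_1+w'_2\mid S_{l+1})-H(w'_1\mid S_{l+1})\le3I.
\end{equation}

Independent random vectors $\xi_1,\xi_2,\xi_3$ satisfy the
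Kaimanovich--Vershik inequality \cite{KV}
\[
 H(\xi_1+\xi_2+\xi_3)-H(\xi_1+\xi_2)\le H(\xi_2+\xi_3)-H(\xi_2),
\]
which says that $I(\xi_3;\xi_1+\xi_2+\xi_3)\le I(\xi_3;\xi_2+\xi_3)$.
We apply it repeatedly, conditionally on $S_{l+1}$. Given $S_{l+1}$ and
$W_1,\dots,W_K$, the sum of the $w'_a$ is uniform on
$U_0:=W_1+\dots+W_K$. Consequently, by \eqref{doubling},
\begin{equation}\label{dimU}
 \E\dim U_0\le H(w'_1+\dots+w'_K\mid S_{l+1})\le e+3KI.
\end{equation}

\smallskip\noindent
\textbf{Step 3: capturing most errors.}
The spaces $W_1,\dots,W_K,W$ are exchangeable. When they are added in this
order, the expected increments of the dimension are non-increasing, and
their sum is at most $D$. So
\[
 \E\bigl(\dim(U_0+W)-\dim U_0\bigr)\le D/K.
\]
Next, the points $u_1^l,\dots,u_T^l$ are exchangeable given $U_0$. Adding
their images under $\phi_s$ to $U_0$ one at a time, the same argument shows
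that the $(n+1)$th increases the dimension with probability at most
$D/(Kn)$. Let $U$ be spanned by $U_0$ and the vectors $\phi_s(u_i^l)$,
$t<i\le T$. By the last bound, \eqref{theta} and \eqref{dimU},
\begin{equation}\label{weak}
 \P\bigl(\phi_s(u_1^l)\notin U\bigr)=O(r/K)=o(1),\qquad
 \E\codim U\ge\theta N_s(k).
\end{equation}
The space $U$ can be generated from $S(t,l+1)$ alone by a randomised
procedure: draw the last $n$ points, add their syndrome, and sample
$W_1,\dots,W_K$.

\smallskip\noindent
\textbf{Step 4: averaging over projections.}
Given $S=S(t,k)$, choose a uniform linear surjection
$A:\F^k\to\F^{l+1}$, compute the syndrome of $AX^k$, and generate $U$ from
it. Let $\widetilde U\subseteq\F^{N_s(k)}$ be the inverse image of $U$
under the linear surjection that sends $\phi_s(z)$ to $\phi_s((Az)^l)$.
Then $\codim\widetilde U=\codim U$. Define
\[
 a(S,z):=\P\bigl(\phi_s(z)\in\widetilde U\mid S\bigr),\qquad
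 b(S):=\E\bigl(\codim\widetilde U\mid S\bigr)/N_s(k).
\]
Both $a(S,u_1^k)$ and $b(S)$ have the form considered in
Lemma~\ref{Lproj}. They thus have variance $2^{-\Omega(L)}$, and their
means are estimated in \eqref{weak}.

Fix $\tau\in(0,\theta/2)$. Let $V(S):=\{z:a(S,z)\ge1-\tau\}$ if
$b(S)\ge\theta-\tau$, and let $V(S)$ be empty otherwise. By Chebyshev's
inequality, $\P(u_1^k\notin V(S))=2^{-\Omega(L)}$.

To bound the rank, fix $S$ with $b(S)\ge\theta-\tau$ and choose a maximal
independent subset of $\phi_s(V(S))$. Each of its members lies in
$\widetilde U$ with probability at least $1-\tau$. Hence
\[
 (1-\tau)\rk_s(V(S))\le\E\bigl(\dim\widetilde U\mid S\bigr)
 \le(1-\theta+\tau)N_s(k).
\]
So $V$ is a locator of density $(1-\theta+\tau)/(1-\tau)<1$. In case (ii)
this density is as small as we please.
\end{proof}

\section{Short lists}\label{S:lists}

A subspace $U\subseteq\F^{N_s(k)}$ divides $\F^k$ into \emph{classes}, with
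$z$ and $z'$ in the same class when $\phi_s(z)+\phi_s(z')\in U$. We first
show that the large classes span little beyond $U$.

\begin{lemma}\label{Lclass}
Let $b\ge3$ be an integer. Let $U^+$ be spanned by $U$ and the vectors
$\phi_s(z)$ for which the class of $z$ has at least $2^b$ points. Then
\[
 \dim U^+-\dim U\le\frac2{b-2}\cdot\frac{N_s(k)}{N_{s-1}(k)}\,\dim U.
\]
\end{lemma}

\begin{proof}
Let $M:=\dim U^+-\dim U$. Choose $M$ classes of size at least $2^b$ whose
images are linearly independent modulo $U$. Let
$\lambda_1,\dots,\lambda_{b-2}$ be independent uniform affine functions
$\F^k\to\F$. Say that a chosen class \emph{splits at $i$} if it contains
points $z,z'$ such that $\lambda_1,\dots,\lambda_{i-1}$ vanish at both,
while $\lambda_i(z)=1$ and $\lambda_i(z')=0$.

The number of points of the class with prescribed values of
$\lambda_1,\dots,\lambda_i$ has mean $\mu\ge4$. By pairwise independence
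its variance is at most $\mu$, so it is zero with probability at most
$1/4$. Thus the class splits at $i$ with probability at least $1/2$. Fix
the $\lambda_i$ so that the total number of splits is at least $(b-2)M/2$.

For each $i$, take one pair $(z,z')$ from every class that splits at $i$,
and let $Y_i$ be the set of the points $z$. The vectors $\phi_s(z)$,
$z\in Y_i$, are independent. By Lemma~\ref{Lrank}(i), there is
$Y_i'\subseteq Y_i$ of size at least $|Y_i|N_{s-1}(k)/N_s(k)$ such that the
vectors $\phi_{s-1}(z)$, $z\in Y_i'$, are independent.

For $i\le b-2$ and $z\in Y'_i$, the vectors $\phi_s(z)+\phi_s(z')$ lie in
$U$. We claim that they are independent. Given a non-trivial relation among
them, let $i$ be the least index that occurs. Evaluate the relation on the
polynomials $\lambda_ip$ with $\deg p\le s-1$. A pair with larger index
contributes 0, and a pair with index $i$ contributes $p(z)$. This gives a
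non-trivial relation among the $\phi_{s-1}(z)$, $z\in Y_i'$, which is
impossible. Hence
\[
 \dim U\ge\sum_i|Y_i'|\ge\frac{(b-2)M}2\cdot\frac{N_{s-1}(k)}{N_s(k)}.
 \qedhere
\]
\end{proof}

We now add errors one at a time, and stop at a step where the span of the
locator grows little. Arguments of this kind are used for secant varieties,
see \cite{Adl,BC}.

\begin{proof}[Proof of Lemma~\ref{LB}]
Let $(t,k)$ be subcritical. Choose $\eta>0$ such that $(T,l)$ is
subcritical, where $T:=t+\lfloor\eta t\rfloor$ and
$l:=k-\lfloor\eta L\rfloor$. Let $V$ be a locator of density $\beta<1$ for
$(T,l)$, as provided by Lemma~\ref{LA}(i). We construct a list for $(t,k)$
of exponent
\[
 \frac{5\beta}{1-\beta}+2\eta.
\]
This proves both parts, since in (ii) first $\eta$ and then $\beta$ may be
taken arbitrarily small. Until the last paragraph we work in $\F^l$, and
write $u_i$ for $u_i^l$ and $S_i$ for $S(i,l)$.

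For $t\le i\le T$, let
\[
 V_i:=\bigl\{z:\P\bigl(z\notin V(S_T)\mid u_1,\dots,u_i\bigr)\le N^{-2}\bigr\}.
\]
This set depends only on $S_i$. By symmetry and Markov's inequality,
\begin{equation}\label{inV}
 \P(u_i\notin V_i)\le N^2\P\bigl(u_i\notin V(S_T)\bigr)=2^{-\Omega(L)}.
\end{equation}
Let $U_i$ be the span of $\phi_s(V_t\cup\dots\cup V_i)$. Build a basis of
$U_T$ step by step, at step $i$ adding vectors $\phi_s(z)$ with $z\in V_i$
according to a fixed rule. At most $D$ points are selected. Each of them,
at the time of its selection, has conditional probability at most $N^{-2}$
of lying outside $V(S_T)$. So \whp{} they all lie in $V(S_T)$, and then
\begin{equation}\label{chain}
 \dim U_T\le\beta N_s(l).
\end{equation}

The spaces $U_i$ increase, and $\dim U_T\le D$ always. We can therefore fix
a deterministic $i$, with $t<i\le T$, such that
\[
 \E(\dim U_i-\dim U_{i-1})\le D/(T-t)=O(r).
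\]
By \eqref{scales}, $\dim U_i-\dim U_{i-1}\le\sqrt m$ \whp. When this
holds, $V_i$ meets at most $2^{\sqrt m}$ classes of $U:=U_{i-1}$.

Apply Lemma~\ref{Lclass} to $U$ with
$b:=\lceil5\beta L/(1-\beta)\rceil+2$. By \eqref{ratios} and
\eqref{chain}, \whp
\[
 \dim U^+\le\tfrac12(1+\beta)N_s(l).
\]
The space $U^+$ is independent of $u_i$, so \eqref{escape} shows that
$\phi_s(u_i)\notin U^+$ \whp. There is then a polynomial $q$ of degree at
most $s$ that annihilates $U^+$ and has $q(u_i)=1$. It vanishes on every
class of size at least $2^b$.

Call a polynomial of degree at most $s$ \emph{thin} if it is non-zero at no
more than $2^{b+\sqrt m}$ points of $V_i$. Let $Z_i$ consist of the points
of $V_i$ at which some thin polynomial is non-zero. Then $Z_i$ depends only
on $S_i$, and the preceding argument and \eqref{inV} show that $u_i\in Z_i$
\whp. The span of the thin polynomials has a basis of at most $D$ thin
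polynomials, and their supports cover $Z_i$. Hence
\[
 \log|Z_i|\le b+\sqrt m+\log D
 =\Bigl(\frac{5\beta}{1-\beta}+o(1)\Bigr)L.
\]
By symmetry, $u_1\in Z_i$ \whp{} too. Fixing suitable values for
$u_{t+1},\dots,u_i$, we obtain a set $Z(S_t)$ that obeys the same bound on
its size and contains $u_1$ \whp.

Finally we return to $\F^k$. Given $S(t,k)$, let $Z^*$ consist of those
$z\in\F^k$ such that, for at least half of the linear surjections
$A:\F^k\to\F^l$, the point $Az$ lies in the set that $Z$ assigns to the
syndrome of $AX^k$. By double counting, $|Z^*|\le2^{k-l+1}\max|Z|$. By
Lemma~\ref{Lproj} and Chebyshev's inequality,
$\P(u_1^k\notin Z^*)=2^{-\Omega(L)}$. So $Z^*$ is the required list.
\end{proof}

\section{Sums of errors}\label{S:sums}

\begin{proof}[Proof of Lemma~\ref{LC}]
Let $c$ be as in \eqref{sub}, and take $\beta:=c/13$. Put
$a:=\lfloor k/2\rfloor$ and $n:=\lfloor t/3\rfloor$, and for $0\le h\le n$
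let
\[
 Y_h:=\{u_i^k+u_{a+i'}^k:1\le i\le a,\ 1\le i'\le h\}.
\]
We first show that, \whp,
\begin{equation}\label{sumrank}
 \rk_s(Y_n)>\beta N_s(k).
\end{equation}

The points $u_1^k,\dots,u_a^k$ are linearly independent \whp. Each point
$u_i^k+u_{a+h}^k$ is uniform given $Y_{h-1}$. So, by \eqref{escape} and a
union bound, the following holds \whp: for every $h$ with
$\rk_s(Y_{h-1})\le N_s(k)/2$, none of these $a$ new points has its image
under $\phi_s$ in the span of $\phi_s(Y_{h-1})$. Assume both events. We may
also assume that $\rk_s(Y_n)\le N_s(k)/2$, since otherwise \eqref{sumrank}
holds.

For each $h$, a uniformly random polynomial of degree at most $s$ that
vanishes on $Y_{h-1}$ equals 1 at any given new point with probability
$1/2$. So some such polynomial $q$ equals 1 on at least $a/2$ of the new
points, and these are affinely independent. The products of $q$ with affine
functions have degree at most $r$, vanish on $Y_{h-1}$, and take arbitrary
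values on those points. Hence $\rk_r(Y_h)\ge\rk_r(Y_{h-1})+a/2$, and
\[
 \rk_r(Y_n)\ge na/2\ge(c/12-o(1))N_r(k).
\]
Now \eqref{sumrank} follows from Lemma~\ref{Lrank}(i).

Suppose that $2\le|\alpha|\le t-2$. Since $t/m\to\infty$, we have
$a+n\le t/2$. Fix a set $J\subseteq\{a+n+1,\dots,t\}$ of size
$\min(|\alpha|,t-|\alpha|)-2$. Consider the indicator vectors of the $an$
sets $J\cup\{i,a+i'\}$, or of their complements if $|\alpha|>t/2$. All
these vectors have weight $|\alpha|$, and their images under $X^k$ form a
translate of $Y_n$. By \eqref{sumrank}, \whp{} at least one image lies
outside $V(S(t,k))$. By symmetry, therefore,
\[
 \P\bigl(X^k\alpha\notin V(S(t,k))\bigr)\ge\frac{1-o(1)}{an}\ge\frac1N.
 \qedhere
\]
\end{proof}

\section{The second moment}\label{S:var}

\begin{proof}[Proof of Lemma~\ref{LD}]
Let $M$ be the $m\times(t+1)$ matrix with columns $z,u_1,\dots,u_t$, and
put $c(B):=\E\chi_B(M)$. By invariance, $c(B)$ depends only on the row
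space of $B$. We use the same notation when $B$ has $k$ rows, so that then
$c(B)=\E\chi_B(M^k)$. No value of $M$ has probability greater than
$2^{-mt}$. So Parseval's identity gives $\sum c(B)^2\le2^m$, where the sum
is over matrices with $m$ rows. By \eqref{orbits}, the matrices with $k$
rows satisfy
\begin{equation}\label{highrank}
 \sum_{B\text{ of rank at least }2}c(B)^2\le2^{m-2j}.
\end{equation}

Next consider rank one. If the row space is spanned by $(0,\alpha)$, then
$c(B)=0$, because $X$ is uniform. If it is spanned by $(1,\alpha)$, then
$c(B)$ equals
\[
 a_\alpha:=\E(-1)^{y\cdot(z+X\alpha)},
\]
where $y$ is any non-zero vector of $\F^m$. Averaging over all $y$ shows
that
\begin{equation}\label{ap}
 |a_\alpha-p_\alpha|\le2^{1-m}.
\end{equation}
We claim that
\begin{equation}\label{sigma}
 \sigma^2:=\sum_{\alpha\text{ not simple}}a_\alpha^2=2^{-\Omega(m)}.
\end{equation}

The $a_\alpha$ are the Fourier coefficients of the function
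$x\mapsto\E\bigl((-1)^{y\cdot z}\mid y^{\mathsf T}X=x\bigr)$ on $\F^t$,
which is bounded by 1. Hence $\sum a_\alpha^2\le1$. As $a_\alpha$ depends
only on $|\alpha|$, it follows that $a_\alpha^2\le2^{-m/4}$ when $\alpha$
is not simple. Define, for $x\in\F^t$ and $v\in\F^m$,
\[
 g(x):=\sum_{\alpha\text{ not simple}}a_\alpha(-1)^{\alpha\cdot x},\qquad
 G(v):=2^{-m}\sum_{y\ne0}(-1)^{y\cdot v}g(y^{\mathsf T}X).
\]
Then $|g|\le1+(t+1)2^{m/4}$, the mean square of $g$ is $\sigma^2\le1$, and
$\E G(z)=(1-2^{-m})\sigma^2$. By Jensen's inequality,
\[
 \bigl(\E G(z)\bigr)^4\le\E\sum_vG(v)^4
 =2^{-3m}\sum_{\substack{y_1+y_2+y_3+y_4=0\\ \text{all }y_i\ne0}}
 \E\prod_{i=1}^4g(y_i^{\mathsf T}X).
\]
There are at most $2^{3m}$ terms with $y_1,y_2,y_3$ independent, and each
equals $\sum_{\alpha\text{ not simple}}a_\alpha^4\le2^{-m/4}$. In every
other term the $y_i$ are equal in pairs. At most $3\cdot2^{2m}$ terms
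involve two distinct vectors, and each of these equals $\sigma^4\le1$. The
remaining $2^m-1$ terms are each at most $\max g^2=O(t^22^{m/2})$. Thus
$\sigma^8=O(2^{-m/4})$, which proves \eqref{sigma}.

Now let $f$ be the function of $M^k$ that indicates the event $z^k\in\cL$.
With Fourier coefficients taken with respect to the uniform measure,
\[
 \widehat f(0)=\sum_B\widehat f(B)^2\le2^{j/2-k},\qquad
 \P(z^k\in\cL)=\sum_B\widehat f(B)c(B).
\]
In the last sum the term $B=0$ is at most $2^{j/2-k}$. By the
Cauchy--Schwarz inequality and \eqref{highrank}, the terms of rank at least
two contribute, in absolute value, at most
\[
 \bigl(2^{j/2-k}\,2^{m-2j}\bigr)^{1/2}=2^{-j/4}.
\]
Likewise, by \eqref{sigma} and since $j=o(m)$, the terms with row space
spanned by $(1,\alpha)$, $\alpha$ not simple, contribute at most
$(2^{j/2-k}\,2^k\sigma^2)^{1/2}=2^{-\Omega(m)}$.

For each simple $\alpha$, Fourier inversion shows that the sum of
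$\widehat f(B)$ over the matrices with row space spanned by $(1,\alpha)$ is
$\P(X^k\alpha\in\cL)-\widehat f(0)$. So the remaining terms add up to
\[
 \sum_{\alpha\text{ simple}}a_\alpha
 \bigl(\P(X^k\alpha\in\cL)-\widehat f(0)\bigr).
\]
There are at most $(t+1)2^{m/4}$ summands. Dropping $\widehat f(0)$, and
replacing $a_\alpha$ by $p_\alpha$ using \eqref{ap}, therefore changes the
sum by $2^{-\Omega(m)}$. The lemma follows.
\end{proof}

\section{The binary symmetric channel}\label{S:bsc}

We finish with the model in which each position is altered independently
with probability $p\le1/2$. The capacity of this channel is $1-h(p)$, where
$h$ is the binary entropy function, and the rate of $\RM(m,m-r-1)$ is
$R=1-N2^{-m}$. Following \cite{ASW}, codes of rate tending to 1 are said to
\emph{achieve capacity} if, for each fixed $\eps>0$, they can be decoded
\whp{} when $h(p)\le(1-\eps)(1-R)$.

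\begin{theorem}
If \eqref{range} holds, then the codes $\RM(m,m-r-1)$ achieve capacity on
the binary symmetric channel.
\end{theorem}

\begin{proof}
Suppose that $2^mh(p)\le(1-\eps)N$ and $p>0$. The expected number of errors
$\mu=2^mp$ then satisfies $\mu\log(1/p)\le(1-\eps)N$. In particular
$\mu\le N$, so $\log(1/p)\ge m-\log N=(1-o(1))m$, and hence
$\mu\le(1-\eps+o(1))N/m$. By Chebyshev's inequality, \whp{} there are at
most $(1-\eps/2)N/m$ errors. Given their number they form a uniformly
random set, which is correctable \whp{} by Theorem~\ref{T1}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS}
E. Abbe \& C. Sandon,
A proof that Reed--Muller codes achieve Shannon capacity on symmetric
channels. \emph{Proc. 64th IEEE FOCS}, 2023. arXiv:2304.02509.

\bibitem{ASSV}
E. Abbe, C. Sandon, V. Shashkov \& M. Viazovska,
Polynomial Freiman--Ruzsa, Reed--Muller codes and Shannon capacity.
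Preprint, 2024. arXiv:2411.13493.

\bibitem{ASW}
E. Abbe, A. Shpilka \& A. Wigderson,
Reed--Muller codes for random erasures and errors.
\emph{IEEE Trans. Inform. Theory} \textbf{61} (2015), 5229--5252.

\bibitem{ASY}
E. Abbe, A. Shpilka \& M. Ye,
Reed--Muller codes: theory and algorithms.
\emph{IEEE Trans. Inform. Theory} \textbf{67} (2021), 3251--3277.

\bibitem{Adl}
B. {\AA}dlandsvik,
Joins and higher secant varieties.
\emph{Math. Scand.} \textbf{61} (1987), 213--222.

\bibitem{BC}
A.T. Blomenhofer \& A. Casarotti,
Nondefectivity of invariant secant varieties.
Preprint, 2023. arXiv:2312.12335.

\bibitem{GGMT}
W.T. Gowers, B. Green, F. Manners \& T. Tao,
On a conjecture of Marton.
\emph{Ann. of Math.} \textbf{201} (2025), 515--549.

\bibitem{KV}
V.A. Kaimanovich \& A.M. Vershik,
Random walks on discrete groups: boundary and entropy.
\emph{Ann. Probab.} \textbf{11} (1983), 457--490.

\bibitem{KS}
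P. Keevash \& B. Sudakov,
Set systems with restricted cross-intersections and the minimum rank of
inclusion matrices.
\emph{SIAM J. Discrete Math.} \textbf{18} (2005), 713--727.

\bibitem{KP}
S. Kopparty \& A. Potukuchi,
Syndrome decoding of Reed--Muller codes and tensor decomposition over
finite fields. \emph{Proc. 29th ACM--SIAM SODA}, 2018. arXiv:1712.06039.

\bibitem{KKM}
S. Kudekar, S. Kumar, M. Mondelli, H.D. Pfister,
E. \c{S}a\c{s}o\u{g}lu \& R. Urbanke,
Reed--Muller codes achieve capacity on erasure channels.
\emph{IEEE Trans. Inform. Theory} \textbf{63} (2017), 4298--4316.

\bibitem{RP}
G. Reeves \& H.D. Pfister,
Reed--Muller codes on BMS channels achieve vanishing bit-error probability
for all rates below capacity.
\emph{IEEE Trans. Inform. Theory} \textbf{70} (2024), 920--949.

\bibitem{SSV}
R. Saptharishi, A. Shpilka \& B.L. Volk,
Efficiently decoding Reed--Muller codes from random errors.
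\emph{IEEE Trans. Inform. Theory} \textbf{63} (2017), 1954--1960.

\bibitem{SS}
O. Sberlo \& A. Shpilka,
On the performance of Reed--Muller codes with respect to random errors and
erasures. \emph{Proc. 31st ACM--SIAM SODA}, 2020. arXiv:1811.12447.

\bibitem{Tao}
T. Tao,
Sumset and inverse sumset theory for Shannon entropy.
\emph{Combin. Probab. Comput.} \textbf{19} (2010), 603--639.

\bibitem{Wei}
V.K. Wei,
Generalized Hamming weights for linear codes.
\emph{IEEE Trans. Inform. Theory} \textbf{37} (1991), 1412--1418.

\end{thebibliography}
\end{document}
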